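\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\aas}{a.a.s.\ }
\newcommand{\e}{\epsilon}
\newcommand{\ex}{\mathbb{E}}
\newcommand{\pr}{\mathbf{Pr}}
\newcommand{\calb}{\mathcal{B}}
\newcommand{\calc}{\mathcal{C}}
\newcommand{\caln}{\mathcal{N}}
\newcommand{\calp}{\mathcal{P}}
\newcommand{\vol}{\mathrm{vol}}

\title{Time and space above the clustering threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the clustering threshold $c^*_r$ of random $r$-XORSAT is a computational threshold for all algorithms, once memory is counted as well as time. Let $r\geq3$. At every density below $c_r^*$, a solution can be found in linear time and polylogarithmic space. At every density above $c^*_r$ there is a $\delta>0$ such that no algorithm finds one in time $n^{1+\delta}$ and space $n^{\delta}$. Moreover, linear time then requires linear space, and an algorithm that writes the variables in order needs time $T$ and space $S$ with $TS=\Omega(n^{1+1/r})$. These bounds are unconditional, and they apply to algebraic methods such as Gaussian elimination.

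The two polynomial bounds follow from a general theorem that converts geometric obstructions in the solution space into time-space lower bounds. We also obtain them for random $r$-SAT above density $(1+o_r(1))2^r\log r/r$, which is asymptotically where its solutions shatter and the known polynomial time algorithms stop.
\end{abstract}

\section{Introduction}

When the density of a random constraint satisfaction problem (CSP) passes a certain constant, its solutions a.a.s.\footnote{Asymptotically almost surely, meaning with probability $1-o(1)$ as the number of variables grows.} break up into many distant clusters. For $r$-SAT with $r$ large, this happens at about the density where all known efficient algorithms stop working~\cite{aco}. A central goal of the area is to turn that coincidence into a theorem. The existing theorems concern particular algorithms, or algorithms whose output is insensitive to small changes in the input.

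Random $r$-XORSAT is the natural place to ask for more. Its clustering threshold $c^*_r$ is known exactly for every $r\geq 3$~\cite{ikkm,am}. Gao and Molloy~\cite{gm} described the clusters just above $c_r^*$, and closed by asking whether the algorithmic difficulties begin exactly there. Yung~\cite{yung} conjectured that no linear time algorithm works above $c^*_r$. But this problem is also the standard reason for doubting that clustering says anything about general algorithms, since Gaussian elimination runs in polynomial time on both sides of the threshold.

In this paper we show that every algorithm is affected by the threshold: above it, time and memory cannot both be small. The argument uses only the geometry of the solutions, and so it extends to $r$-SAT. We begin with the model of computation.

\subsection{Time and space}

Our random instances all have the following form. Fix $r\geq3$, a density $c>0$, and a finite set $\Sigma$ of {\em labels}, each specifying a subset of $\{0,1\}^r$. There are $n$ Boolean variables and $m=\lfloor cn\rfloor$ constraints. Each constraint $a$ independently receives a uniform $r$-tuple of distinct variables and a uniform label $b_a$. It is satisfied if the values on its tuple lie in the set specified by $b_a$. The tuples form the {\em underlying hypergraph} $G$. In $r$-XORSAT the label is the right-hand side of an equation over GF(2). In $r$-SAT it is the one forbidden pattern.

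\begin{definition}
A {\em program} for $G$ is a deterministic machine with finitely many states. In each state it may read one label and may write the value of one variable. The state and the label read determine the next state. The program has {\em time} $T$ if it always halts within $T$ steps, and {\em space} $S$ if it has at most $2^S$ states. It {\em finds} an assignment if it writes each variable exactly once. It is {\em ordered} if it writes $x_1,x_2,\ldots,x_n$ in that order.
\end{definition}

This is the usual multi-output branching program~\cite{bc}. It may depend on $G$ in any way, so all computation involving only $G$ is free. An algorithm with random access to a read-only input, a write-only output, time $T$ and $S$ bits of working memory yields a program with time $T$ and space $O(S+\log n)$. Randomized algorithms are covered by fixing the best random string. We always assume $T\geq n$ and $S\geq\log_2 n$, as otherwise nothing is found.

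\subsection{Random linear equations}

The clustering threshold of $r$-XORSAT is the density at which $G$ acquires a 2-core, that is, a non-empty subhypergraph of minimum degree at least 2. In our normalization it is
\[c^*_r=\min_{\mu>0}\frac{\mu}{r(1-e^{-\mu})^{r-1}},\]
so $c^*_3=0.818\ldots$, while solutions exist up to density $0.917\ldots$.

\begin{theorem}\label{tbelow}
For $r\geq3$ and $c<c^*_r$, there is an algorithm that \aas solves random $r$-XORSAT in expected time $O(n)$ and space $(\log n)^{O(1)}$, writing the variables in order.
\end{theorem}

Here the algorithm is a word RAM, and the input lists the variables of each equation and the equations of each variable. Our main result is that this is impossible at every higher density.

\begin{theorem}\label{txor}
For $r\geq3$ and $c>c^*_r$ there is a $\delta>0$ with the following property. In each of the cases below, \aas $G$ has no program with time $T=T(n)$ and space $S=S(n)$ that finds a solution of random $r$-XORSAT for at least a $1/n$ fraction of the label vectors:
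\begin{enumerate}
\item[(a)] $T\leq n^{1+\delta}$ and $S\leq n^{\delta}$;
\item[(b)] $TS\leq\delta n^{1+1/r}$ and the program is ordered;
\item[(c)] $T\leq\delta n\log(n/S)$.
\end{enumerate}
In cases (a) and (b) this remains true if the assignment may violate $\delta n$ equations.
\end{theorem}

Thus, for ordered output in 3-XORSAT, the product of time and space jumps from $n^{1+o(1)}$ to $\Omega(n^{4/3})$ at $c^*_3$. Part (c) proves Yung's conjecture for all algorithms with $o(n)$ bits of memory. Part (a) rules out, among others, every local algorithm whose radius is a small multiple of $\log n$.

\subsection{Other CSP's}

\begin{theorem}\label{tsat}
For every $\kappa>1$ there is an $r_0$ such that for $r\geq r_0$ and $c\geq\kappa2^r\log r/r$, parts (a) and (b) of Theorem~\ref{txor} hold for random $r$-SAT. Again the assignment may violate $\delta n$ clauses.
\end{theorem}

Below $(1-o_r(1))2^r\log r/r$, solutions can be found in polynomial time~\cite{fix}, and they exist up to density about $2^r\log2$. We do not prove an analogue of Theorem~\ref{tbelow} for $r$-SAT.

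Both theorems come from a general one. Its hypothesis says that one cannot keep a nearly satisfying assignment, by small moves, while the instance slowly changes.

\begin{definition}
Let $N=N(n)\to\infty$ with $N=o(n/\log n)$. Place each constraint independently into a uniformly chosen one of $N$ {\em groups} $J_1,\ldots,J_N$. The {\em resampling process} starts from a uniform label vector $b^0$. It obtains $b^t$ from $b^{t-1}$ by choosing new uniform labels for the group $J_i$ with $i\equiv t \pmod N$. A {\em sweep} consists of $N$ steps.
\end{definition}

\begin{definition}
An {\em $\e$-walk} through $W$ sweeps is a sequence of pairs $(t_j,x^j)$ whose times run from $0$ to $WN$ in increments of $0$ or $1$, and whose consecutive assignments differ on at most $\e n$ variables. The $W$ sweeps are {\em $\e$-passable} if there is such a walk in which each $x^j$ violates at most $\e n$ constraints under the labels $b^{t_j}$.

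The CSP has a {\em barrier} if there are constants $\e>0$ and $W$ such that, for every sequence $N$ as above, \aas $G$ and the groups are such that $W$ sweeps are $\e$-passable with probability less than $e^{-\e n}$.
\end{definition}

\begin{theorem}\label{tgen}
If a random CSP has a barrier, then parts (a) and (b) of Theorem~\ref{txor} hold for it, even if the assignment may violate $\delta n$ constraints.
\end{theorem}

The difficulty is that a small program need not be insensitive to its input. It can compute the parity of all the labels and let that bit redirect its entire output, and it can do so many times during a run. We show that something weaker survives. When only one group of labels varies, each short stage of the run has few possible outputs. Revealing a small random sample of the stages then determines the cluster of the whole output. The sample carries much less information than the group does, so we can resample the group almost freely while staying in that cluster. Repeating this passes the barrier.

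\subsection{Related Work}

The clusters of $r$-XORSAT were identified in~\cite{mrz} and established in~\cite{ikkm,am}. The closest hardness result at $c^*_r$ is due to Yung~\cite{yung}. It covers sequential local algorithms with particular local rules, for $r\geq9$ or $r\geq13$ depending on the rule, and it too works with the 2-core.

Our notion of a barrier is a form of the overlap gap property of Gamarnik and Sudan~\cite{gs}, in the ensemble version of~\cite{cgpr}. That property is known to obstruct local algorithms, low degree polynomials and shallow circuits (see eg.~\cite{gjw}). For $r$-SAT, Bresler and Huang~\cite{bh} ruled out low degree polynomials above about $4.911\cdot2^r\log r/r$. We use their overlap entropy and their first moment scheme, with a different choice of assignments that gives the constant 1. Huang and Sellke~\cite{hs} reached degree $o(n)$ and small success probabilities by running a reversible chain on instances, and Lemma~\ref{lchain} builds on that idea. All of these arguments rely on the algorithm being insensitive.

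Time-space tradeoffs for functions with many output bits are usually proved by the method of Borodin and Cook~\cite{bc}; see~\cite{abr} for matrix problems and~\cite{yz} for a discussion. That method needs a few correct output values to be hard to guess. It does not apply directly here, because there are exponentially many solutions and almost any few values extend to one. Our proof of Theorem~\ref{txor}(c) follows the idea of Bazzi and Mitter~\cite{bm}, who showed that good codes cannot be encoded in linear time and sublinear space. Large distance alone cannot give (a), since some good codes have encoders with time $n^{1+o(1)}$ and polylogarithmic space~\cite{cm}. The known time-space bounds for SAT, such as~\cite{wil}, concern worst-case instances. We know of no earlier superlinear bound for general programs on random $r$-SAT or $r$-XORSAT.

Revealing a random sample in order to remove correlations is the pinning method of~\cite{mon,rt}. Our use of it also resembles the sampling argument of Katz and Trevisan~\cite{kt}.

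\medskip
{\em A remark on notation.} Logarithms are natural unless marked. We write $H$ for entropy and $I$ for mutual information. Implicit constants may depend on $r,c,\Sigma$. We use the standard facts that \aas $G$ has maximum degree at most $\log n$ and that its squared degrees sum to $O(n)$. By the Cauchy-Schwarz inequality, \aas
\begin{equation}\label{edeg}
\mbox{for every $x>0$, any $xn$ variables have total degree $O(\sqrt{x}\,n)$.}
\end{equation}

\section{Turning a program into a walk}\label{swalk}

In this section we prove Theorem~\ref{tgen}, using two lemmas that are proved in Section~\ref{slink}.

\begin{definition}
Let $\Phi$ be a set of labelled constraints. Two assignments are {\em $\eta$-linked in $\Phi$} if they are joined by a sequence of assignments, each violating at most $\eta n$ constraints of $\Phi$, in which consecutive members differ on at most $\eta n$ variables.
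\end{definition}

We write $b_{-i}$ for the labels outside $J_i$, and $\Phi_{-i}$ for the constraints outside $J_i$ with those labels.

\begin{lemma}\label{lchain}
There is a constant $C$ such that the following holds for all $\eta>0$, $W\geq1$ and large $n$. Fix $G$, and groups of size at most $2m/N$. Let $\calb$ contain at least a $1/(2n)$ fraction of the label vectors. For each $b\in\calb$, let $X(b)$ be an assignment violating at most $\eta n$ constraints.

Take $b$ uniform in $\calb$, and let $\Lambda_1,\ldots,\Lambda_N$ be random variables. Let $p_i$ be the probability that $X(b)$ and $X(b')$ are not $\eta$-linked in $\Phi_{-i}$, where $b'$ is a conditionally independent copy of $b$ given $(b_{-i},\Lambda_i)$. If
\begin{equation}\label{ehyp}
\sum_i I(b;\Lambda_i\mid b_{-i})\leq\eta n\qquad\mbox{and}\qquad\sum_ip_i\leq\eta N,
\end{equation}
then $W$ sweeps are $2\eta$-passable with probability at least $e^{-CW\eta n}$.
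\end{lemma}

\begin{proof}
Fix $i$. Set $b''=b'$ if $X(b)$ and $X(b')$ are linked, and $b''=b$ otherwise. The pair $(b,b')$ is exchangeable and being linked is symmetric, so $b''$ is uniform in $\calb$. We have
\[H(b'\mid b)\geq H(b'\mid b,\Lambda_i)=H(b\mid b_{-i},\Lambda_i)=H(b\mid b_{-i})-I(b;\Lambda_i\mid b_{-i}),\]
and $H(b\mid b_{-i})\geq\log|\calb|-H(b_{-i})\geq|J_i|\log|\Sigma|-\log(2n)$. Given $b$ and $b''$, we can specify $b'$ by saying whether the two were linked and, if not, listing its labels in $J_i$. Hence
\begin{equation}\label{estep}
H(b''\mid b)\geq(1-p_i)|J_i|\log|\Sigma|-I(b;\Lambda_i\mid b_{-i})-\log(4n).
\end{equation}

Now run a Markov chain from a uniform member of $\calb$ for $WN$ steps. At step $t$, use the transition $b\mapsto b''$ for the group $i\equiv t\pmod N$. Every state of the chain is uniform in $\calb$. So by (\ref{ehyp}), (\ref{estep}) and $N\log n=o(n)$, its trajectory has entropy at least $(W+1)m\log|\Sigma|-CW\eta n$. The number of possible trajectories is at least the exponential of this.

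Each of them is a possible outcome of the resampling process. Each is $2\eta$-passable, since we can concatenate the linking sequences and $|J_i|\leq\eta n$. The resampling process is uniform on $|\Sigma|^{(W+1)m}$ outcomes, and the lemma follows.
\end{proof}

The next two lemmas supply the variables $\Lambda_i$. In both, $\Phi$ is any set of constraints of $G$ with any labels. The first is for ordered programs.

\begin{lemma}\label{lord}
Let $L=\lfloor n^{1/r}\rfloor$, and split the variables into intervals $V_1,\ldots,V_L$ whose sizes differ by at most one. For every $0<\eta<1$ there are $\delta>0$ and $K\geq1$ such that \aas $G$ has the following property.

Let $X$ be a random assignment that always violates at most $\delta n$ constraints of $\Phi$, and let $h=\frac1L\sum_\ell H(X|_{V_\ell})$. For every integer $s\geq1$ there is a $\Lambda$ with $I(X;\Lambda)\leq sh$ such that two conditionally independent copies of $X$ given $\Lambda$ fail to be $\eta$-linked with probability at most $\eta/2+K\sqrt{h/s}$.
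\end{lemma}

\begin{lemma}\label{lany}
For every $0<\eta<1$ there is a $\delta>0$ such that \aas $G$ has the following property, where $L=\lceil\sqrt n\rceil$ and $M=n^{2\delta}$.

Let $Z=(Z_1,\ldots,Z_L)$ be random partial assignments, each taking at most $e^M$ values. Suppose that their domains always partition the variables and have size at most $M\sqrt n$, and that their union $X$ always violates at most $\delta n$ constraints of $\Phi$. Then there is a $\Lambda$ with $I(Z;\Lambda)\leq4L/M$ such that two conditionally independent copies of $Z$ given $\Lambda$ yield $\eta$-linked assignments with probability at least $1-\eta$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{tgen}]
Take $\e,W$ from the barrier, and choose $\eta$ with $2\eta\leq\e$ and $CW\eta\leq\e$. Suppose that $G$ has a program of the forbidden kind, where $\delta\leq\eta$ is small. Write $X(b)$ for its output. We will verify (\ref{ehyp}) for almost all choices of the groups; Lemma~\ref{lchain} then contradicts the barrier. The groups \aas have size at most $2m/N$, by the Chernoff bound. In both cases $\Lambda_i$ is obtained by applying one of the two lemmas conditionally on $b_{-i}$, with $\Phi=\Phi_{-i}$, and is generated from the program's output and fresh randomness.

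(a) Take $\delta,L,M$ from Lemma~\ref{lany} and set $N=L$. Cut each run into $L$ {\em stages} of at most $n^{1/2+\delta}+1$ steps, and let $Z_\ell$ be what is written during stage $\ell$. Call $b$ {\em spread} if every stage of its run reads at most $3n^\delta$ distinct labels from each group. The program does not depend on the groups. So by the Chernoff bound, each fixed $b$ is spread with probability $1-o(1)$. Hence \aas at least half of the successful $b$ are spread, and we let $\calb$ be the set of those.

Given $b_{-i}$, the value of $Z_\ell$ is determined by the state at the start of stage $\ell$ and at most $3n^\delta$ labels. So it takes at most $2^S|\Sigma|^{3n^\delta}\leq e^M$ values. Lemma~\ref{lany} gives $p_i\leq\eta$, and bounds the total information by $4NL/M=o(n)$.

(b) Take $L,K$ and the intervals from Lemma~\ref{lord}. Set $N=\lceil\gamma n/S^2\rceil$ for a small constant $\gamma$. This is a valid choice because $\log_2n\leq S\leq n^{1/r}$. Let $\calb$ be the set of successful $b$, and let stage $\ell$ end when the last variable of $V_\ell$ is written.

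Let $q_{\ell,i}$ be the expected number of reads from $J_i$ during stage $\ell$, so $\sum_{\ell,i}q_{\ell,i}\leq T$. Given $b_{-i}$ and its starting state, the stage is a decision tree on the labels in $J_i$. The entropy of its leaf is at most $\log|\Sigma|$ times its expected depth. Therefore
\[\frac1{NL}\sum_{i,\ell}H(X|_{V_\ell}\mid b_{-i})\leq S+\frac{T\log|\Sigma|}{NL}\leq2S,\]
provided that $\delta$ is small in terms of $\gamma$. Apply Lemma~\ref{lord} with $s=\lceil8K^2S/\eta^2\rceil$. By Jensen's inequality, the average of the $p_i$ is at most $\eta/2+K\sqrt{2S/s}\leq\eta$. The total information is at most $2NsS$, which is at most $\eta n$ if $\gamma$ is small.
\end{proof}

\section{Linking the outputs}\label{slink}

Let $X,X'$ be conditionally independent copies given $\Lambda$. For a set $A$ of variables, the {\em hybrid} $X^A$ agrees with $X'$ on $A$ and with $X$ elsewhere. If a constraint has variable set $a$, then Pinsker's and Jensen's inequalities give
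\begin{equation}\label{epin}
\pr(X^A\mbox{ violates it})\leq\pr(X\mbox{ violates it})+\sqrt{I(X|_{a\cap A};X|_{a\setminus A}\mid\Lambda)}.
\end{equation}
We will split the variables into at most $3/\eta$ parts $A_1,A_2,\ldots$ of size at most $\eta n$, and pass from $X$ to $X'$ through the hybrids for $A=A_1\cup\cdots\cup A_j$. If each of these violates at most $\nu n$ constraints in expectation, then Markov's inequality gives
\begin{equation}\label{emark}
\pr(X,X'\mbox{ are not $\eta$-linked})\leq3\nu/\eta^2.
\end{equation}

\subsection{Lemma~\ref{lord}}

\begin{proof}[Proof of Lemma~\ref{lord}]
Write $Y_\ell=X|_{V_\ell}$. Choose $\theta$ uniformly from $\{0,\ldots,s-1\}$, and choose $\ell_1,\ell_2,\ldots$ independently and uniformly from $[L]$. Let $\Lambda$ record $\theta$, the indices $\ell_1,\ldots,\ell_\theta$ and the values $Y_{\ell_1},\ldots,Y_{\ell_\theta}$. Then $I(X;\Lambda)\leq sh$.

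Let $g(j)$ be the average over the indices of $H(Y_{\ell_{j+1}}\mid Y_{\ell_1},\ldots,Y_{\ell_j})$. This is non-negative and non-increasing, and $g(0)=h$. For $k\in[L]^r$ put
\[\tau(k)=\sum_{j=1}^rH(Y_{k_j}\mid\Lambda)-H(Y_{k_1},\ldots,Y_{k_r}\mid\Lambda).\]
By the chain rule, the average of $\tau(k)$ is $\frac1s\sum_{\theta<s}\sum_{j<r}(g(\theta)-g(\theta+j))\leq r^2h/s$.

Let $n_k$ be the number of constraints whose tuple lies in $V_{k_1}\times\cdots\times V_{k_r}$. The number of pairs of constraints with the same $k$ has mean and variance $O(n)$, so \aas $\sum_kn_k^2=O(n)$. This is the only property of $G$ that we need.

Take each part $A_j$ to be a union of intervals. For a constraint counted by $n_k$, the information in (\ref{epin}) is at most $\tau(k)$. So the expected number of constraints that a hybrid violates is at most
\[\delta n+\sum_kn_k\sqrt{\tau(k)}\leq\delta n+\Big(\sum_kn_k^2\Big)^{1/2}\big(L^rr^2h/s\big)^{1/2}=\delta n+O(n\sqrt{h/s}).\]
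The lemma follows from (\ref{emark}) with $\delta=\eta^3/6$.
\end{proof}

\subsection{Lemma~\ref{lany}}

An unordered program can write neighbouring variables in the same stage, or in correlated stages, and then many constraints stay correlated after pinning. The following lemma shows that such correlations cannot hold a large set of variables together. It is proved in Appendix~\ref{acut}.

\begin{lemma}\label{lcut}
For every $0<\eta<1$ there is a $0<\delta\leq\eta^3/10$ such that \aas $G$ has the following property, where $L=\lceil\sqrt n\rceil$ and $M=n^{2\delta}$.

Partition the variables into blocks $V_1,\ldots,V_L$ of size at most $M\sqrt n$, and let $\Gamma$ be any graph on $[L]$ with maximum degree at most $M^{13r}$. Call two variables {\em close} if their blocks are equal or adjacent in $\Gamma$. Then the variables can be split into at most $3/\eta$ parts of size at most $\eta n$, so that at most $\eta^3n/10$ constraints contain two close variables from different parts.
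\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lany}]
Take $\delta$ from Lemma~\ref{lcut}. We pin twice.

{\em Step 1: fixing the blocks.} Let $P$ contain each $k\in[L]$ independently with probability $M^{-2}$. Call a value $z$ of $Z$ {\em regular} if the following holds for every $\ell$ and every possible value $\zeta$ of $Z_\ell$: if the domain of $\zeta$ meets more than $M^4$ of the domains of $z_1,\ldots,z_L$, then it meets the domain of $z_k$ for some $k\in P\setminus\{\ell\}$. Each $z$ fails to be regular with probability at most
\[Le^M(1-M^{-2})^{M^4-1}=o(1).\]
Let $\Lambda'$ record $P$, the values $Z_k$ for $k\in P$, and whether $Z$ is regular. Then $I(Z;\Lambda')\leq L/M+\log2$. If $Z$ is not regular we put $\Lambda=\Lambda'$. From now on, condition on a value of $\Lambda'$ for which it is regular.

Fix one value $z^*$ that is still possible, and let $V_\ell$ be the domain of $z^*_\ell$. For $k\in P\setminus\{\ell\}$ we have $Z_k=z_k^*$, so the domain of $Z_k$ misses $V_\ell$. By regularity, $V_\ell$ meets at most $M^4$ of the domains of $Z$. Hence $Y_\ell=X|_{V_\ell}$ takes at most $(Le^M+1)^{M^4}$ values, and $H(Y_\ell)\leq M^6$.

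{\em Step 2: removing most correlations.} Let $Q$ contain each $k\in[L]$ independently with probability $\beta$, and write $Y_Q=(Y_k)_{k\in Q}$. With expectations taken over $Q$, put
\[f(\beta)=\sum_\ell\ex H(Y_\ell\mid Y_Q),\qquad w(\ell,k)=\ex I(Y_\ell;Y_k\mid Y_Q).\]
Differentiating gives
\[-f'(\beta)=\sum_{\ell,k}\ex I(Y_\ell;Y_k\mid Y_{Q\setminus\{k\}})\geq\sum_{\ell,k}w(\ell,k).\]
Since $0\leq f\leq LM^6$, there is a $\beta\in[M^{-7},2M^{-7}]$ with $\sum_{\ell,k}w(\ell,k)\leq LM^{13}$. Fix that $\beta$, and let $\Lambda$ record $\Lambda'$, $Q$ and $Y_Q$. This adds at most $\beta LM^6\leq2L/M$ to the information, so the total is at most $4L/M$.

Call a pair $\ell\neq k$ {\em heavy} if $w(\ell,k)\geq M^{-7r}$. There are at most $LM^{13+7r}$ heavy pairs, and they do not depend on $Q$. Let $B,B'\subseteq[L]$ be disjoint, with $|B|+|B'|\leq r$ and no heavy pair between them. We claim that
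\begin{equation}\label{elight}
\ex I(Y_B;Y_{B'}\mid Y_Q)\leq r^2M^{-14}.
\end{equation}
By the chain rule, the left side is a sum of at most $r^2$ terms $\ex I(Y_\ell;Y_k\mid Y_{Q\cup D})$ with $\ell\in B$, $k\in B'$ and $|D|\leq r-2$. The set $Q\cup D$ is distributed as $Q$ conditioned on $D\subseteq Q$. So each term is at most $\beta^{-(r-2)}w(\ell,k)\leq M^{-14}$, which proves (\ref{elight}).

{\em Step 3: choosing the parts.} At most $L/M^5$ blocks lie in more than $M^{13r}$ heavy pairs. They contain $O(n/M^4)$ variables, so they meet $o(n)$ constraints. Let $\Gamma$ consist of the heavy pairs that avoid these blocks, and take the parts given by Lemma~\ref{lcut}.

Set aside the $o(n)$ constraints just mentioned and the exceptional constraints of Lemma~\ref{lcut}. Every hybrid divides the variables of any other constraint into two sets whose blocks are distinct and form no heavy pair across the division. By (\ref{epin}) and (\ref{elight}), each hybrid therefore violates at most $\delta n+\eta^3n/10+o(n)\leq\eta^3n/4$ constraints in expectation. By (\ref{emark}), the two copies fail to be linked with probability at most $3\eta/4$. Adding the probability $o(1)$ that $Z$ is not regular completes the proof.
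\end{proof}

\section{Above the clustering threshold}

\subsection{Theorem~\ref{txor}}

Let $c>c^*_r$ and put $c_0=(c+c^*_r)/2$. We divide the equations, independently of their tuples, into $(c_0+o(1))n$ {\em old} ones and the remaining {\em new} ones. Let $\calc$ be the set of variables in the 2-core of the old equations. A.a.s.\ $|\calc|=\Theta(n)$~\cite{mol}. Let $E$ be the set of new equations with all of their variables in $\calc$. There is a constant $\rho>0$ such that \aas $|E|\geq\rho n$.

The old equations make $\calc$ rigid, and the values on $\calc$ determine the labels in $E$. For $Y\subseteq\calc$, let $\vol(Y)$ be its total degree in that 2-core. The next lemma is proved in Appendix~\ref{acore}.

\begin{lemma}\label{lcore}
For every sufficiently small $\alpha>0$ there is a $\gamma>0$ such that a.a.s.: every $Y\subseteq\calc$ with $\alpha n\leq\vol(Y)\leq2\alpha n$ meets more than $\gamma n$ equations of the 2-core in exactly one variable.
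\end{lemma}

\begin{proof}[Proof of Theorem~\ref{txor}(a,b)]
By Theorem~\ref{tgen}, it suffices to find a barrier. Take $W=1$, and let the new equations be those in the first $t^*=\lfloor(1-c_0/c)N\rfloor$ groups. Using (\ref{edeg}), choose $\alpha$ so small that any $\alpha n$ variables meet at most $\rho n/8$ equations. Take $\gamma$ from Lemma~\ref{lcore}. Choose $\e<\min\{\gamma/2,\rho/16\}$ so small that any $\e n$ variables have total degree at most $\alpha n$.

Suppose that the sweep is $\e$-passable. Follow the walk up to time $t^*$, and let $Y_j$ be the set of variables in $\calc$ on which $x^j$ differs from $x^0$. The old labels do not change during this period. So an old equation of the 2-core that meets $Y_j$ exactly once is violated by $x^0$ or by $x^j$. There are at most $2\e n<\gamma n$ of these, and so $\vol(Y_j)\notin[\alpha n,2\alpha n]$. The volume starts at $0$ and changes by at most $\alpha n$ per step. Hence it stays below $\alpha n$.

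At time $t^*$, then, all but $\rho n/8$ equations of $E$ have the same left-hand side under $x^j$ as under $x^0$. It follows that $b^{t^*}$ and $b^0$ differ on at most $\rho n/8+2\e n\leq|E|/4$ equations of $E$. But all of those labels have been resampled. By Hoeffding's inequality this has probability at most $e^{-|E|/8}<e^{-\e n}$.
\end{proof}

For part (c) we use Theorem 1 of~\cite{am}. It gives a constant $0<\alpha<1$ such that \aas any two solutions of the old equations, for the same labels, differ on at most $\log n$ or at least $\alpha n$ variables of $\calc$.

\begin{proof}[Proof of Theorem~\ref{txor}(c)]
Suppose there is such a program, and write $T=Kn$, so $1\leq K\leq\log n$. Put $p=\alpha/4$ and $\sigma=p^{K/\rho}$. Cut each run into $L=\lceil CK^2\rceil$ stages of at most $2T/L$ steps, where $C$ is a large constant. {\em Hide} each stage independently with probability $p$.

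Fix a successful $b$. By Hoeffding's inequality, the hidden stages write at least $2pn$ values with probability at most $e^{-p^2L/K}\leq\sigma/4$. If the label of $a\in E$ is read in $k_a$ stages, then no visible stage reads it with probability $p^{k_a}$. As $\sum k_a\leq T$, convexity shows that the expected number of these unread labels is at least $\sigma|E|$. So there are at least $u=\sigma\rho n/2$ of them with probability at least $\sigma/2$.

Hence, for some fixed choice of hidden stages, at least $\sigma2^m/(4n)$ successful vectors $b$ have fewer than $2pn$ hidden values and at least $u$ unread labels in $E$. Encode each such $b$ by its labels outside $E$, the starting states of the stages, and the labels in $E$ read by the visible stages, in order of first reading. There are at most $2^{m-u+LS}$ codes.

The code determines everything written by the visible stages. So two vectors with the same code yield solutions of the same old equations that differ on fewer than $\alpha n$ variables, and hence on at most $\log n$ variables of $\calc$. The values on $\calc$ determine the labels in $E$. Thus at most $(n+1)^{\log n}$ vectors share a code. Comparing the counts gives $u\leq LS+O(\log^2n)$, that is,
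\[ne^{-O(K)}=O(K^2S+\log^2n).\]
This forces $K=\Omega(\log(n/S))$, a contradiction if $\delta$ is small.
\end{proof}

\subsection{Theorem~\ref{tsat}}

Following~\cite{bh}, we let $H(y^0,\ldots,y^k)$ denote the entropy of $(y^0_v,\ldots,y^k_v)$ for a uniformly random variable $v$. Conditional entropies of assignments are defined in the same way.

Consider a list of assignments $y^0,\ldots,y^k$ with times $s_0\leq\cdots\leq s_k$. Choose variables $v_1,\ldots,v_r$ independently and uniformly. Call $y^i$ {\em fresh} if, for each $i'<i$, either $s_i-s_{i'}\geq N$ or $y^i$ and $y^{i'}$ differ on some $v_j$. Let $\caln$ be the expected number of fresh members. The list is {\em cheap} if it has at most $r^2$ members and
\[H(y^0,\ldots,y^k)\leq(1-r^22^{-r})\,c\,2^{-r}\caln-1.\]
The next lemma is deterministic. It is proved in Appendix~\ref{asat}.

\begin{lemma}\label{lcheap}
Let $\kappa>1$, let $r$ be large in terms of $\kappa$, and let $c\geq\kappa2^r\log r/r$ and $\e\leq r^{-2}$. Then every $\e$-walk through $r^2$ sweeps contains a cheap list.
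\end{lemma}

\begin{proof}[Proof of Theorem~\ref{tsat}]
We show that there is a barrier with $W=r^2$. Fix a cheap list and consider one clause. Given its tuple and group, each $y^i$ violates it at time $s_i$ with probability $2^{-r}$. Two members that are fresh on that tuple both do so with probability at most $4^{-r}$: either they face independent labels, or they face the same label with different patterns. By inclusion-exclusion, some member violates the clause with probability at least
\[p_0=(1-r^22^{-r})2^{-r}\caln-O(1/n),\]
where the error term accounts for the tuple having distinct variables.

The clauses are independent. If each member violates at most $\e n$ clauses, then at most $r^2\e n$ clauses are violated by some member. For small $\e$, this has probability at most
\[\sum_{j\leq r^2\e n}\binom mj(1-p_0)^{m-r^2\e n}\leq e^{-p_0m+n/4}\leq e^{-nH(y^0,\ldots,y^k)-3n/4+O(1)}.\]

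There are $n^{O(1)}$ choices for the times and for the distribution of $(y^0_v,\ldots,y^k_v)$. At most $e^{nH(y^0,\ldots,y^k)}$ lists have a given distribution. So by Lemma~\ref{lcheap}, the sweeps are $\e$-passable with probability at most $e^{-n/2}$. By Markov's inequality, \aas the probability given $G$ and the groups is at most $e^{-n/4}$. Now apply Theorem~\ref{tgen}.
\end{proof}

\section{Future directions}

Our bounds say nothing about algorithms that use linear space, and these include WalkSAT and backtracking solvers as they are normally run. With linear space a program can store all the labels, so Yung's conjecture in full needs a model that charges for computation. It would also be interesting to prove that simulated annealing needs exponential time at every density above $c^*_r$.

We would like to know the right tradeoff. When the equations are linearly independent, a solution is a fixed linear function of the labels, so there is an ordered program with $TS=O(n^2)$. Is $TS\geq n^{2-o(1)}$ for all $c>c^*_r$? For $r$-SAT, is there an algorithm as in Theorem~\ref{tbelow} up to density $(1-o_r(1))2^r\log r/r$?

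Finally, the constant $\delta$ that we obtain in Theorem~\ref{txor} tends to zero as $c$ approaches $c^*_r$. We do not know how the cost grows in the range $c=c^*_r+n^{-\Theta(1)}$ studied in~\cite{gm}.

\appendix
\begin{center}{\bf Appendix}\end{center}

\section{Proof of Lemma~\ref{lcut}}\label{acut}

Put $\xi=\eta^3/20$ and $\delta=\xi/(200r)$. Given the blocks and $\Gamma$, choose within each constraint a spanning forest of the closeness graph on its $r$ variables. Let $F$ be the multigraph formed by all of these forests, and let $e(U)$ be the number of its edges inside a set $U$. We claim that a.a.s., for all such choices,
\begin{equation}\label{esparse}
e(U)\leq|U|+\xi n\qquad\mbox{for every set $U$ of variables.}
\end{equation}

A violation is witnessed by four things:
\begin{itemize}
\item the set $U$, with at most $2^n$ choices;
\item the blocks of its $u=|U|$ members, with at most $L^u$ choices, each block receiving at most $M\sqrt n$ of them;
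\item the graph $\Gamma$, with at most $(L+1)^{LM^{13r}}=e^{o(n)}$ choices;
\item a forest on the $r$ positions of each constraint, with more than $u+\xi n$ edges in all, for which there are at most $2^{r^2m}$ choices.
\end{itemize}
Fix these. Expose the variables of each constraint so that in its forest every parent precedes its children. A child must be a member of $U$ that is close to its parent. There are at most $(M^{13r}+1)M\sqrt n$ candidates, so this has conditional probability at most $M^{14r}/\sqrt n<1$. The expected number of witnesses is therefore at most
\[e^{O(n)}\max_{u\leq n}L^u\left(\frac{M^{14r}}{\sqrt n}\right)^{u+\xi n}\leq e^{O(n)}n^{56r\delta n-\xi n/2}=o(1).\]
This proves (\ref{esparse}).

Let $U$ be the union of the components of $F$ with more than $\eta n/2$ vertices. There are at most $2/\eta$ of them, so by (\ref{esparse}) we can turn them into trees by deleting at most $\xi n+2/\eta$ edges. In each tree, repeatedly take a lowest vertex with more than $\eta n/2$ descendants, counting itself, and delete the edges at that vertex. This happens at most $2/\eta$ times and deletes $O(\log n)$ edges.

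Every component now has at most $\eta n/2$ vertices. Pack the components into at most $3/\eta$ parts of size at most $\eta n$. If a constraint contains close variables from different parts, then an edge of its forest was deleted. There are at most $2\xi n=\eta^3n/10$ such constraints. \qed

\section{Proof of Lemma~\ref{lcore}}\label{acore}

This is the first moment calculation of~\cite{mrz}, with some violated equations allowed. We use the following facts about the 2-core~\cite{mol,cw}. Let $\mu$ be the larger root of $\mu=rc_0(1-e^{-\mu})^{r-1}$. Then \aas its total degree $\Delta$ and its number $Q_2$ of variables of degree 2 satisfy
\[\Delta=(\mu(1-e^{-\mu})+o(1))n,\qquad Q_2=(\tfrac12\mu^2e^{-\mu}+o(1))n.\]
Given its degrees $d_v$, the 2-core is uniformly random. So we may generate it in the configuration model, by assigning $d_v$ copies of each $v$ at random to the $\Delta$ positions in its equations. The result is simple with probability bounded away from zero~\cite{cc}.

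The decreasing function $(r-1)\mu/(e^\mu-1)$ equals 1 at the minimizer in the definition of $c^*_r$. Our $\mu$ is larger than that minimizer. So for some constant $\zeta>0$, \aas
\begin{equation}\label{esub}
2(r-1)Q_2/\Delta\leq e^{-\zeta}.
\end{equation}

Fix $t\in[\alpha n,2\alpha n]$. For $0<z\leq1$, the number of sets $Y$ of volume $t$ is at most $z^{-t}\prod_v(1+z^{d_v})\leq z^{-t}\exp(Q_2z^2+nz^3)$. Taking $z^2=t/(2Q_2)$ gives the bound
\[(2eQ_2/t)^{t/2}e^{O(\alpha^{3/2}n)}.\]
The copies of a fixed $Y$ occupy a uniformly random set of $t$ positions. For $0<y\leq1$, the number of such sets that meet at most $\gamma n$ equations exactly once is at most
\[\sum_{s\leq\gamma n}\binom{\Delta/r}{s}r^s\;y^{-t}\left(1+\binom r2y^2+2^ry^3\right)^{\Delta/r}.\]
Taking $y^2=t/((r-1)\Delta)$ gives the bound
\[(e(r-1)\Delta/t)^{t/2}e^{O(\alpha^{3/2}n)+O(\gamma\log(1/\gamma)n)}.\]
Finally, $\binom\Delta t\geq(e\Delta/t)^te^{-O(\alpha^2n)}$. So the expected number of bad sets of volume $t$ is at most
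\[\left(\frac{2(r-1)Q_2}{\Delta}\right)^{t/2}e^{O(\alpha^{3/2}n)+O(\gamma\log(1/\gamma)n)}.\]
By (\ref{esub}), this is at most $e^{-\zeta\alpha n/4}$ if $\alpha$ is small and $\gamma$ is small in terms of $\alpha$. Summing over $t$ proves the lemma. \qed

\section{Proof of Lemma~\ref{lcheap}}\label{asat}

In this appendix, asymptotic notation refers to $r\to\infty$. Put $\ell=\log r$, $R=\lceil\ell^{3/4}\rceil$ and $h_0=\ell^{3/2}/r$. Fix $0<\lambda<1$ with $\kappa(1-e^{-\lambda})>\lambda$.

\medskip
{\em Claim.} If $\calp$ is a list of at most $r^2$ assignments and $H(x\mid\calp)>h_0$, then with probability $1-o(1)$, $x$ differs on $v_1,\ldots,v_r$ from every member of $\calp$.

\medskip
To prove this, let $p(v)$ be the conditional probability of the value $x_v$ given the values of $\calp$ at $v$. Put $\xi_j=\min\{-\log p(v_j),3\ell\}$. Truncation lowers the mean by at most $3\ell/r^3$, so $\sum_j\xi_j$ has mean $\mu\geq\ell^{3/2}/2$. Its variance is at most $3\ell\mu$. By Chebyshev's inequality, with probability $1-o(1)$ we have $\sum_j\xi_j\geq3\ell$, and so $\prod_jp(v_j)\leq r^{-3}$.

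Now condition on the values of $\calp$ at $v_1,\ldots,v_r$. The pattern of $x$ that we observe has conditional probability $\prod_jp(v_j)$. The probability that this is at most $r^{-3}$ while the pattern is one of those of $\calp$ is at most $r^2\cdot r^{-3}$. This proves the claim.

\medskip
We choose points of the walk in $r$ rounds. Each round has a {\em root} followed by $R$ further points, so there are at most $r^2$ points in all. Each choice advances the time by at most $N$, so the walk is long enough.

The first root is $x^0$. In a later round, let $\calp$ be the list from the earlier rounds and let $s$ be the time of its last member. The root is the {\em last} point $x$ of the walk that has time less than $s+N$ and $H(x\mid\calp)\leq h_0$. It exists, since the last member of $\calp$ qualifies. Every point after the root either has time at least $s+N$ or satisfies the hypothesis of the claim. So it meets the freshness condition relative to $\calp$ with probability $1-o(1)$.

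Within a round, let $U$ be the set of variables on which the points chosen so far in that round are not all equal. The next choice is the {\em first} later point $x$ that differs from the root on at least $\lambda n/r$ variables outside $U$, or whose time exceeds that of the previous choice by $N$.

In either case, $x$ differs from the root on at most $(\lambda/r+\e)n$ variables outside $U$. In particular $|U|=O(Rn/r)$ throughout. Writing $h_2$ for the binary entropy function, the entropy of $x$ given all earlier choices is at most
\[\frac{|U|}{n}\log2+h_2(\lambda/r+\e)\leq(\lambda+o(1))\frac{\ell}{r}.\]
In the first case, with probability at least $1-e^{-\lambda}$ some $v_j$ is a variable outside $U$ on which $x$ differs from the root. Then $x$ differs there from every earlier point of its round. In the second case the freshness condition holds automatically. So $x$ is fresh with probability at least $1-e^{-\lambda}-o(1)$.

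Summing over the list, its entropy is at most
\[\log2+rh_0+(\lambda+o(1))R\ell=(\lambda+o(1))R\ell,\]
while $c2^{-r}\caln\geq(\kappa(1-e^{-\lambda})-o(1))R\ell$. By the choice of $\lambda$, the list is cheap for large $r$. \qed

\section{Below the clustering threshold}

We prove Theorem~\ref{tbelow}. In each round of the {\em parallel stripping process}, all variables of degree at most 1 are removed along with their equations. For $c<c^*_r$, \aas nothing remains after $t^*=O(\log\log n)$ rounds~\cite[Theorem 1]{jmt}.

Assign each equation to the lowest-numbered variable that has degree 1 in it in the round when it is removed. Set the unassigned variables to 0. If an equation is assigned to $v$, then each of its other variables is unassigned or is removed after $v$. So back-substitution defines a solution $x$. We compute each $x_v$ separately.

Let $B(v,t)$ consist of the variables and equations within distance $t$ of $v$. Let $\tau(v)$ be the least $t\geq1$ such that every variable within distance $t$ of $v$ is removed within $t$ rounds. Back-substitution from $v$ follows increasing round numbers, so it stays within distance $\tau(v)$ of $v$. Hence $B(v,2t+2)$ determines whether $\tau(v)\leq t$ and, if so, it determines $x_v$. The work involved is polynomial in its size. For $v=1,\ldots,n$ the algorithm tries $t=1,2,\ldots,t^*$ in turn, and writes $x_v$ as soon as it can.

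The standard comparison with a branching process gives a constant $C$ such that
\begin{equation}\label{eball}
\pr(|B(v,t)|\geq yC^t)\leq e^{1-y}\qquad\mbox{for all $t\geq1$ and $y>0$.}
\end{equation}
So \aas all the balls that we examine have polylogarithmic size. We halt if one does not, and this gives the space bound.

For $t\leq t^*$, the ball $B(v,t)$ can be coupled to the Poisson tree with failure probability $(\log n)^{O(1)}/n$ (see~\cite[Section 3]{jmt}). So the probability $p_t$ that $v$ survives $t$ rounds is at most $q_t+n^{-1/2}$, where $q_0=1$ and $q_{t+1}=1-\exp(-rcq_t^{r-1})$. Since $c<c^*_r$, this recursion has no positive fixed point, and $q_t\to0$. Also $q_{t+1}\leq rcq_t^2$, so $q_t$ decays doubly exponentially.

By symmetry, the Cauchy-Schwarz inequality and (\ref{eball}),
\[\pr(\tau(v)>t)\leq\ex\big(|B(v,t)|\,\mathbf{1}_{v\mbox{\scriptsize\ survives $t$ rounds}}\big)\leq e^{O(t)}p_t^{1/2}.\]
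Applying the same two inequalities again, the expected time spent on $v$ is at most
\[O(1)+\sum_{t=1}^{t^*}e^{O(t)}p_t^{1/4}=O(1).\]
Thus the expected total time is $O(n)$. \qed

\end{document}
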